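\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\HM}{\mathit{HM}}
\newcommand{\HMb}{\overline{\mathit{HM}}}
\newcommand{\HFh}{\widehat{\mathit{HF}}}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}

\title{A monodromy theorem for the Floer homology of 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

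\begin{document}

\begin{abstract}
We describe the action of the mapping class group of an arbitrary closed, oriented 3-manifold on its rational monopole Floer homology, up to finite index and extensions. Every composition factor occurs in the exterior algebra of the first homology. As an application, we show that the spectral radius of a diffeomorphism on Floer homology is the Mahler measure of its action on first homology. The proof transfers the action to the double of the support, using a decomposition which comes from the graph TQFT for hat Heegaard Floer homology.
\end{abstract}

\maketitle

\section{Introduction}

The Heegaard Floer groups of Ozsv\'ath and Szab\'o \cite{OSProperties} and the monopole Floer groups of Kronheimer and Mrowka \cite{KM} are isomorphic invariants of a closed, oriented 3-manifold $Y$ \cite{KLT,CGH,Taubes}. Both are functorial for cobordisms, and both are representations of a mapping class group. In the Heegaard Floer setting, this is the based mapping class group \cite{JTZ}.

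Zemke \cite{Zemke} used his graph TQFT to compute the part of this representation which comes from moving the basepoint $p$. With coefficients in $\bF:=\Z/2\Z$, a loop $\gamma\in\pi_1(Y,p)$ acts on $\HFh(Y,p)$ by
\begin{equation}\label{eq:pi1}
\gamma_*=\id+\Phi_p\circ A_{[\gamma]},
\end{equation}
where $A_{[\gamma]}$ is the homology action and $\Phi_p$ counts disks which cross $p$ once. Thus a large non-abelian group acts unipotently, in a way which is governed by $H_1(Y)$. In this paper we show that first homology governs the action of the entire mapping class group, up to finite index and unipotent corrections.

Over $\bF$, every mapping class has finite order on $\HFh$, so we work in characteristic zero. We use the monopole theory, whose cobordism maps are constructed over $\Z$ in \cite{KM}. We write
\[
\HM(Y)
\]
for the ``to'' version of monopole Floer homology with coefficients in $\Q$, summed over all $\Spin^c$ structures. It corresponds to $\mathit{HF}^+(Y)$. We write $\MCG(Y)$ for the group of isotopy classes of orientation preserving diffeomorphisms.

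\subsection{The action of the mapping class group}

The space $\HM(Y)$ is a union of finite dimensional representations of $\MCG(Y)$. By a composition factor of $\HM(Y)$, we mean a composition factor of one of these. Our main result is the following:

\begin{thm}\label{thm:main}
Let $Y$ be a closed, connected, oriented 3-manifold. There is a finite index subgroup $G\subseteq\MCG(Y)$ such that every composition factor of $\HM(Y)$, as a representation of $G$, is a composition factor of $\Lambda^*H_1(Y;\Q)$.
\end{thm}

There is no hypothesis on the prime decomposition, the geometry or the Betti numbers of $Y$. The group $\MCG(Y)$ can be as complicated as a product of mapping class groups of surfaces, braid groups and automorphism groups of free groups. Most of this complexity is lost in Floer homology:

\begin{cor}\label{cor:torelli}
The kernel of the action of $\MCG(Y)$ on $H_1(Y;\Q)$ has a finite index subgroup which acts on $\HM(Y)$ through a nilpotent group of unipotent operators.
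\end{cor}

\subsection{Eigenvalues and Dehn twists}

If $f\in\MCG(Y)$ has eigenvalues $\mu_1,\dots,\mu_b$ on $H_1(Y;\C)$, we write
\[
M(f):=\prod_{j=1}^b\max(1,|\mu_j|)
\]
for the Mahler measure of its characteristic polynomial. The next statement is an analog of the monodromy theorem of algebraic geometry.

\begin{thm}\label{thm:eigen}
Every eigenvalue of $f_*$ on $\HM(Y)\otimes\C$ has the form
\[
\zeta\cdot\mu_{j_1}\cdots\mu_{j_k},\qquad k\ge0,\quad j_1<\dots<j_k,
\]
where $\zeta$ is a root of unity. The largest modulus of an eigenvalue is exactly $M(f)$. In particular, a power of $f$ is unipotent on $\HM(Y)$ if and only if a power of $f$ is unipotent on $H_1(Y;\Q)$.
\end{thm}

For example, suppose that $f$ is supported in a Seifert piece $F\times S^1\subseteq Y$, where it equals $\phi\times\id$ for a pseudo-Anosov map $\phi$. The growth rate of $f_*^n$ is determined by the action of $\phi$ on $H_1(F)$. It does not depend on the stretch factor of $\phi$, or on the rest of $Y$.

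The diffeomorphism in equation~\eqref{eq:pi1} is a Dehn twist along a torus which encloses $\gamma$. The shape of that formula persists for every torus. If $T\subseteq Y$ is an embedded torus and $a\in H_1(T;\Z)$, we write $t_a$ for the Dehn twist along $T$ in the direction $a$.

\begin{thm}\label{thm:twist}
There are an integer $m\ge1$ and a linear map $L\colon H_1(T;\Z)\to\End(\HM(Y))$ such that
\[
(t_a^m)_*=\id+L(a)\quad\text{and}\quad L(a)\circ L(b)=0
\]
for all $a$ and $b$.
\end{thm}

Theorem~\ref{thm:eigen} also constrains the invariants of closed 4-manifolds:

\begin{cor}\label{cor:closed}
Let $X_1$ and $X_2$ be compact, connected, oriented 4-manifolds with $\partial X_1=Y=-\partial X_2$ and $b^+(X_1)\ge2$. Let $m_n$ be the sum of the Seiberg--Witten invariants of $X_1\cup_{f^n}X_2$, over the $\Spin^c$ structures of expected dimension zero. There are constants $C$ and $c$ such that $|m_n|\le Cn^cM(f)^n$ for all $n\ge1$.
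\end{cor}

\subsection{Diffeomorphisms with prescribed support}

Suppose $N$ is a compact, connected, oriented 3-manifold with non-empty boundary. We write $\Gamma(N)$ for the group of isotopy classes of diffeomorphisms of $N$ relative to $\partial N$, and $DN=\partial(N\times[0,1])$ for the double. The group $\Gamma(N)$ acts on every manifold which contains $N$. In particular, it acts on $DN$, through the top copy of $N$. The graph TQFT shows that this last action is universal:

\begin{prop}\label{prop:HF-double}
If an element of the group ring $\bF[\Gamma(N)]$ annihilates $\HFh(DN)$, then it annihilates $\HFh(Y,p)$ whenever $N\subseteq Y\setminus\{p\}$.
\end{prop}

The proof of Theorem~\ref{thm:main} has three steps. First, we use surgery exact triangles to prove a version of Proposition~\ref{prop:HF-double} in characteristic zero. Second, we find a single $N\subseteq Y$ which supports a finite index subgroup of $\MCG(Y)$, and whose double is a connected sum of circle bundles. Third, we change the Euler numbers of these bundles, away from $N$, until all of the Floer homology comes from reducible solutions.

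Several earlier results are close in spirit. Sarkar \cite{Sarkar} computed a basepoint moving map on link Floer homology. Lin, Ruberman and Saveliev \cite{LRS} studied the Lefschetz numbers of finite order diffeomorphisms. Exterior powers of the homology of a surface appear in Donaldson's treatment of the Meng--Taubes formula \cite{Donaldson}, and in Jabuka and Mark's computation for $S^1\times\Sigma_g$ \cite{JM}. Theorem~\ref{thm:twist} is a counterpart of the torus surgery formula of Morgan, Mrowka and Szab\'o \cite{MMS}. Cutting along the boundary of a thickened 3-manifold is also the method used by Juh\'asz and Zemke for concordance surgery \cite{JZ}. We are not aware of an earlier description of the action for general $Y$.

Our results have three limitations. They say nothing when $\MCG(Y)$ is finite, as it is for hyperbolic $Y$. They do not determine the extensions between the composition factors, which can be non-trivial: Gompf's infinite order cork twist \cite{Gompf} is a Dehn twist of a homology sphere whose powers are distinguished by Seiberg--Witten invariants. Finally, the statements in characteristic zero are proved only for the monopole theory. We use its isomorphism with Heegaard Floer homology only to compare dimensions.

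\section{Background}

Closed 3-manifolds are connected and oriented, unless we say otherwise. Circle bundles have oriented total space, but may have non-orientable base.

\subsection{Monopole Floer homology}\label{sec:HM}

We recall the following from \cite[Section~3]{KM}.

The space $\HM(Y)$ is a $\Q[U]$-module. It is the direct sum of a finite dimensional module on which $U$ is nilpotent, and of finitely many \emph{towers} $\Q[U,U^{-1}]/U\Q[U]$. We write $t(Y)$ for the number of towers. The action of $\MCG(Y)$ commutes with $U$. Hence $\HM(Y)$ is the union of the finite dimensional representations $\ker U^j$.

A connected cobordism $W\colon Y_0\to Y_1$, together with a homology orientation and a $\Spin^c$ structure $\frs$, gives a map
\[
\HM(W,\frs)\colon\HM(Y_0)\to\HM(Y_1).
\]
These maps are invariant under diffeomorphisms, and change sign with the homology orientation. Each element is killed by $\HM(W,\frs)$ for all but finitely many $\frs$. The total maps $\HM(W):=\sum_\frs\HM(W,\frs)$ satisfy the composition law. The mapping cylinder of $f$ induces $f_*$.

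The mapping cone of $U$ is defined over $\Z$, and its homology is finitely generated. With coefficients in $\bF$, this homology is isomorphic to $\HFh(Y)$ \cite{KLT,CGH,Taubes}. The universal coefficient theorem therefore gives
\begin{equation}\label{eq:dimension}
t(Y)+2\dim_\Q\bigl(\HM(Y)/U\HM(Y)\bigr)\le\dim_\bF\HFh(Y).
\end{equation}

\subsection{The reducible solutions}

For each torsion $\Spin^c$ structure $\frs$, the reducible solutions give a graded $\Q[U,U^{-1}]$-module $\HMb(Y,\frs)$. Write $\HMb(Y)$ for the direct sum of these. There is an equivariant map
\[
i\colon\HMb(Y)\to\HM(Y),
\]
whose image is the sum of the towers. On each torsion summand, $i$ is an isomorphism in all sufficiently large degrees.

\begin{thm}[{\cite[Section~35.1]{KM}}]\label{thm:KM}
For torsion $\frs$, a finite filtration gives a spectral sequence converging to $\HMb(Y,\frs)$, with
\[
E^2=E^3=\Lambda^*H^1(Y;\Q)\otimes\Q[U,U^{-1}].
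\]
Up to a non-zero constant and a power of $U$, the differential $d^3$ is contraction with the triple cup product form. Furthermore, $E^4=E^\infty$.
\end{thm}

In particular, $t(Y)$ is the product of $|\Tors H_1(Y;\Z)|$ and the dimension of the homology of $\Lambda^*H^1(Y;\Q)$ under this contraction. It follows that $t$ is multiplicative under connected sums.

\begin{lem}\label{lem:natural}
A diffeomorphism $f$ which fixes $\frs$ acts on this spectral sequence. Its action on $E^2$ is $\pm\Lambda^*(f^{-1})^*\otimes\id$.
\end{lem}

\begin{proof}
In \cite[Sections~33 and~35]{KM}, the perturbation is chosen to come from a Morse function on the torus of flat connections. The chain complex is then the Morse complex of this torus, coupled to the family of Dirac operators, and it is filtered by the Morse index.

The diffeomorphism $f$ carries one such set of choices to another, and $f_*$ is the resulting identification followed by a continuation map. We compute the continuation map using a path of choices of the same kind. Its trajectories project to Morse continuation trajectories on the torus, so it is filtered. On $E^1$, it is the Morse continuation map, tensored with the continuation map for a single Dirac operator. The latter is a degree preserving automorphism of $\Z[U,U^{-1}]$, and hence is $\pm\id$. Finally, the homology of the torus is $\Lambda^*H^1(Y)$, on which $f$ acts by $\Lambda^*(f^{-1})^*$.
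\end{proof}

\subsection{Surgery triads}

A \emph{surgery triad} consists of three Dehn surgeries on a knot, along slopes which pairwise intersect once. With a suitable cyclic order, consecutive manifolds are joined by 2-handle cobordisms $W_j\colon Y_j\to Y_{j+1}$.

\begin{thm}[{\cite[Section~4]{LRS}, \cite{QY}}]\label{thm:triangle}
There is an exact triangle
\[
\cdots\to\HM(Y_0)\to\HM(Y_1)\to\HM(Y_2)\to\HM(Y_0)\to\cdots
\]
whose maps have the form $\sum_\frs\epsilon_j(\frs)\HM(W_j,\frs)$, for some signs $\epsilon_j(\frs)$.
\end{thm}

We will not need to know the signs. We also use the corresponding triangle for $\HFh$ \cite{OSProperties}, and the following topological fact.

\begin{thm}[{\cite[Proposition~1]{Culler}, \cite[Theorem~1.4]{Ni}}]\label{thm:generate}
Suppose a class of closed 3-manifolds contains $S^3$, and contains the third member of any surgery triad of which it contains two. Then it contains every closed 3-manifold.
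\end{thm}

\subsection{Mapping class groups of 3-manifolds}

We use two consequences of geometrization and classical 3-manifold topology. See \cite{HongMcC} for a survey.

\begin{lem}\label{lem:irreducible}
Suppose $Y$ is irreducible and is not $T^3$. There is a (possibly empty) disjoint union $P\subseteq Y$ of circle bundles over compact surfaces with boundary, such that the diffeomorphisms supported in $P$ represent a finite index subgroup of $\MCG(Y)$.
\end{lem}

\begin{proof}
If $Y$ is non-Haken, hyperbolic or a Sol manifold, then $\MCG(Y)$ is finite. The same holds if $Y$ is flat with holonomy of order greater than 2. In these cases we take $P=\emptyset$.

The flat manifold with holonomy of order 2 has mapping class group commensurable with $\SL_2(\Z)$. A finite index subgroup is generated by twists along tori which are vertical for its Seifert fibration over $S^2(2,2,2,2)$.

In the remaining cases, Dehn twists along essential tori generate a finite index subgroup \cite{Johannson}. Each such torus is isotopic to a JSJ torus, or to a vertical torus in a Seifert piece, which may be all of $Y$.

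In the cases of the last two paragraphs, remove from each Seifert piece neighborhoods of the singular fibers and of one regular fiber. Let $P$ be the union of the resulting circle bundles, together with disjoint collars of the JSJ tori.
\end{proof}

Now write
\[
Y=Y_1\#\cdots\#Y_r\#k(S^1\times S^2),
\]
with each $Y_i$ irreducible. We view $Y$ as a punctured $S^3$, to which we attach the punctured summands $Y_i^\circ$ and $k$ copies of $S^2\times[0,1]$. A \emph{slide} drags one of the $Y_i^\circ$, or one end of a copy of $S^2\times[0,1]$, around a loop in the rest of the manifold. It is supported near the union of a sphere and an arc. Up to twists along spheres, it depends only on the homotopy class of the loop.

Let $K\subseteq\MCG(Y)$ be the subgroup which preserves the system of attaching spheres. Let $S$ be the subgroup generated by slides and by twists along the attaching spheres. By \cite{McCullough}, $K$ and $S$ generate $\MCG(Y)$. Since $K$ normalizes $S$, we have
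\begin{equation}\label{eq:SK}
\MCG(Y)=S\cdot K.
\end{equation}
The images of the groups $\Gamma(Y_i^\circ)$, together with the sphere twists, generate a finite index subgroup of $K$.

\section{Passing to the double}

Throughout this section, $N$ is compact and connected, with non-empty boundary, and $\Gamma:=\Gamma(N)$. All embeddings of $N$ preserve orientation. Basepoints in $DN$, and the balls used to form connected sums with $DN$, lie in the bottom copy of $N$. They are fixed by $\Gamma$.

\subsection{Hat Heegaard Floer homology}

If $N\subseteq Y$ and $g\in\Gamma$, we obtain the mapping cylinder of $g$ on $Y$ by cutting $Y\times[0,1]$ along $\Int(N)\times\{\tfrac23\}$ and regluing by $g$. Equivalently, we remove
\[
X:=N\times[\tfrac13,\tfrac23]
\]
and glue it back using the diffeomorphism of $\partial X=DN$ induced by $g$.

\begin{proof}[Proof of Proposition~\ref{prop:HF-double}]
Let $q\in DN$ be the basepoint. Decorate $X$ with a short arc ending at $q$. The graph TQFT of \cite{Zemke} gives an element $v\in\HFh(DN,q)$.

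View $W:=(Y\times[0,1])\setminus\Int X$ as a cobordism from $Y\sqcup DN$ to $Y$. Decorate it with $\{p\}\times[0,1]$, together with an arc from $q$ to the midpoint of this strand. After gluing, the graph is $\{p\}\times[0,1]$ with one trivial strand attached. The trivial strand does not change a regular neighborhood of the graph, so it does not change the map. The composition law gives
\[
g_*(x)=\widehat F_W(x\otimes g_*v)
\]
for all $g\in\Gamma$ and $x\in\HFh(Y,p)$. Both sides extend linearly to $\bF[\Gamma]$, which proves the claim.
\end{proof}

\subsection{Controlled representations}

In the monopole theory we use only cobordisms with connected ends, and we must allow for signs. The following definitions handle the signs. A representation of $\Gamma$ over $\Q$ is \emph{locally finite} if it is the union of its finite dimensional subrepresentations.

\begin{define}
A locally finite representation $V$ is \emph{controlled} if, for each finite dimensional subrepresentation $V_0$, there is a finite index subgroup $\Gamma'\subseteq\Gamma$ such that every composition factor of $V_0|_{\Gamma'}$ is a composition factor of $\Lambda^*H_1(N;\Q)|_{\Gamma'}$. A closed 3-manifold $Y$, with an embedding $N\subseteq Y$, is \emph{good} if $\HM(Y)$ is controlled.
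\end{define}

If the condition holds for $\Gamma'$, then it holds for every finite index subgroup of $\Gamma'$. We may therefore pass to a finite index subgroup any finite number of times.

\begin{lem}\label{lem:homology}
Suppose $N\subseteq Y$. For any subgroup of $\Gamma$, the representations $\Lambda^*H_1(N;\Q)$ and $\Lambda^*H_1(Y;\Q)$ have the same set of composition factors.
\end{lem}

\begin{proof}
The kernel of $H_1(N)\to H_1(Y)$ lies in the image of $H_1(\partial N)$. The cokernel embeds in $H_1(Y\setminus\Int N,\partial N)$. The group $\Gamma$ acts trivially on both. Hence the semisimplifications of $H_1(N;\Q)$ and $H_1(Y;\Q)$ agree, up to trivial summands.

The composition factors of an exterior algebra depend only on the semisimplification. Adding a trivial summand replaces the exterior algebra by two copies of itself.
\end{proof}

\begin{lem}\label{lem:triad}
Consider a surgery triad on a knot which is disjoint from $N$. If two of its members are good, then so is the third.
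\end{lem}

\begin{proof}
Let $\varphi=\sum_\frs\epsilon(\frs)\HM(W,\frs)$ be one of the maps of Theorem~\ref{thm:triangle}, and let $V_0$ be a finite dimensional subrepresentation of its domain. We first show that $\varphi|_{V_0}$ is equivariant for a finite index subgroup.

Each $g\in\Gamma$ extends over $W$, as the identity on the 2-handle. Hence
\[
\HM(W,g_*\frs)\circ g_*=\chi(g)\,g_*\circ\HM(W,\frs),
\]
where $\chi\colon\Gamma\to\{\pm1\}$ is the action on homology orientations. The set of $\frs$ for which $\HM(W,\frs)|_{V_0}\ne0$ is finite and $\Gamma$-invariant. The subgroup of $\ker\chi$ which fixes this set pointwise has finite index, and commutes with $\varphi$ on $V_0$.

Now let $V'\xrightarrow{\psi}V\xrightarrow{\varphi}V''$ be three consecutive terms of the triangle, with $V'$ and $V''$ controlled. Let $V_0\subseteq V$ be a finite dimensional subrepresentation. Choose finite dimensional subrepresentations $V_0'\subseteq V'$ and $V_0''\subseteq V''$ with
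\[
V_0\cap\ker\varphi\subseteq\psi(V_0')\quad\text{and}\quad\varphi(V_0)\subseteq V_0''.
\]
On a finite index subgroup, both $\psi|_{V_0'}$ and $\varphi|_{V_0}$ are equivariant. For this subgroup, $V_0$ is an extension of a subrepresentation of $V_0''$ by a subquotient of $V_0'$. Hence $V$ is controlled.
\end{proof}

\subsection{Monopole Floer homology}

\begin{lem}\label{lem:double}
Suppose $N\subseteq Y$, and let $V_0\subseteq\HM(Y)$ be a finite dimensional subrepresentation. For all sufficiently large $j$, the subrepresentation
\[
V_1:=\ker U^j\subseteq\HM(Y\#DN)
\]
has the following property. There is a finite index subgroup $\Gamma'\subseteq\Gamma$ such that every element of $\Q[\Gamma']$ which annihilates $V_1$ also annihilates $V_0$.
\end{lem}

Here $\Gamma$ acts on $Y\#DN$ only through the summand $DN$.

\begin{proof}
We may assume that $V_0\ne0$. Let $A\subseteq Y\times[0,1]$ be the union of $Y\times[0,\tfrac16]$, the manifold $X$, and a neighborhood of a vertical arc which joins $Y\times\{\tfrac16\}$ to the bottom face of $X$. Let $B$ be the closure of its complement. These are connected cobordisms
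\[
A\colon Y\to Y\#DN\quad\text{and}\quad B\colon Y\#DN\to Y.
\]
Gluing $A$ to $B$ by the action of $g\in\Gamma$ on $Y\#DN$ gives the mapping cylinder of $g$ on $Y$. Fix homology orientations of $A$ and $B$. The composition law gives
\begin{equation}\label{eq:double}
g_*=\pm\HM(B)\circ g_*\circ\HM(A),
\end{equation}
with a sign which may depend on $g$.

Take $j$ large enough that $V_1$ contains $\HM(A)(V_0)$. Let $\mathbf G$ be the Zariski closure of the image of $\Gamma$ in $\GL(V_0)\times\GL(V_1)$. The two equations
\[
u=\pm\HM(B)\circ w\circ\HM(A)|_{V_0}
\]
define closed subsets of the set of pairs $(u,w)\in\mathbf G$. They cover $\mathbf G$ by equation~\eqref{eq:double}. They are disjoint, since $u\ne0$. Hence the identity component of $\mathbf G$ lies in one of them.

Let $\Gamma'$ be the preimage of the identity component. On $V_0$, equation~\eqref{eq:double} holds with one fixed sign for all $g\in\Gamma'$. It therefore extends linearly to $\Q[\Gamma']$.
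\end{proof}

\begin{prop}\label{prop:double}
If $DN$ is good, then every closed 3-manifold which contains $N$ is good.
\end{prop}

\begin{proof}
Consider the class of closed 3-manifolds $Z$ for which $Z\#DN$ is good. It contains $S^3$ by hypothesis. A knot in $Z$ may be moved off of the connected sum ball, so Lemma~\ref{lem:triad} shows that this class satisfies the hypothesis of Theorem~\ref{thm:generate}. Hence $Z\#DN$ is good for every $Z$.

Now suppose $N\subseteq Y$, and let $V_0$, $V_1$ and $\Gamma'$ be as in Lemma~\ref{lem:double}. Since $Y\#DN$ is good, we may shrink $\Gamma'$ so that the composition factors of $V_1$ occur in $\Lambda^*H_1(N;\Q)$.

Let $R$ be the image of $\Q[\Gamma']$ in $\End(V_1)$. Lemma~\ref{lem:double} says that $V_0$ is an $R$-module. Every simple $R$-module is a quotient of $R$, and $R$ embeds in a finite direct sum of copies of $V_1$. Hence every composition factor of $V_0$ is a composition factor of $V_1$.
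\end{proof}

\section{Elementary 3-manifolds}

In this section, we find a supply of manifolds which are good for every embedding of every $N$.

\begin{lem}\label{lem:orientable}
For each $g\ge0$ there is an $n_0(g)>0$ with the following property. If $Z$ is a circle bundle over the orientable surface of genus $g$, with Euler number $n$ satisfying $|n|\ge n_0(g)$, then $\dim\HFh(Z)\le t(Z)$.
\end{lem}

\begin{proof}
The group $H^1(Z;\Q)$ is pulled back from the base, so the triple cup product vanishes. Hence $t(Z)=|n|2^{2g}$.

The group $H_2(Z)$ is generated by vertical tori. By the adjunction inequality, $\HFh(Z)$ is supported in the $|n|$ torsion $\Spin^c$ structures. Up to orientation, $Z$ is $|n|$-surgery on the Borromean knot in $\#2g(S^1\times S^2)$, whose knot Floer homology has dimension $2^{2g}$ \cite[Section~9]{OSKnots}.

For large $|n|$, the large surgery formula \cite[Section~4]{OSKnots} computes each torsion summand of $\HFh(Z)$ from a subquotient $C\{\max(i,j-s)=0\}$ of the knot complex. In a reduced model, this subquotient has $2^{2g}$ generators.
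\end{proof}

\begin{lem}\label{lem:nonorientable}
If $Z$ is a circle bundle over a closed non-orientable surface, then $\dim\HFh(Z)\le t(Z)$.
\end{lem}

\begin{proof}
Suppose the base is a connected sum of $h$ projective planes. Then $b_1(Z)=h-1$, and the torsion subgroup of $H_1(Z;\Z)$ has order 4. Again $H^1(Z;\Q)$ is pulled back from the base, so $t(Z)=2^{h+1}$. We prove that $\dim\HFh(Z)\le2^{h+1}$ by induction on $h$.

If $h=1$, then $Z$ is elliptic or is $\mathbb{RP}^3\#\mathbb{RP}^3$. It is an L-space \cite{OSLens}, and the dimension is 4.

If $h\ge2$, choose a M\"obius band in the base whose complement is non-orientable. Its preimage $Q$ is the twisted $I$-bundle over the Klein bottle. The manifold $Q$ has a second Seifert fibration, over a disk, with invariants $(2,1)$ and $(2,-1)$. Write $\phi$ for its regular fiber, and $\sigma\subseteq\partial Q$ for the boundary of the section used to define these invariants. The curve $\sigma$ is torsion in $H_1(Q)$. So is the fiber of the original circle bundle. These two curves are therefore parallel in $\partial Q$.

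Replacing the invariant $(2,-1)$ by $(1,0)$ and by $(1,-1)$ gives a surgery triad. The two replacements turn $Q$ into solid tori with meridians $2\sigma\mp\phi$. Each meridian meets $\sigma$ once. Hence the other two members of the triad are circle bundles over the connected sum of $h-1$ projective planes. The exact triangle gives $\dim\HFh(Z)\le2^h+2^h$.
\end{proof}

\begin{define}
A closed 3-manifold is \emph{elementary} if it is a connected sum of copies of $S^3$, $S^1\times S^2$ and $T^3$, and of bundles as in Lemmas~\ref{lem:orientable} and~\ref{lem:nonorientable}.
\end{define}

\begin{prop}\label{prop:elementary}
An elementary manifold $Z$ is good, for any embedding $N\subseteq Z$.
\end{prop}

\begin{proof}
Both $\dim\HFh$ and $t$ equal $1$ for $S^3$, $2$ for $S^1\times S^2$, and $6$ for $T^3$. For the last value of $\dim\HFh$, see \cite{OSAbs}. Both are multiplicative under connected sums, so the two lemmas give $\dim\HFh(Z)\le t(Z)$. By inequality~\eqref{eq:dimension}, $U$ is surjective on $\HM(Z)$. Thus $\HM(Z)$ is a sum of towers, and is a quotient of $\HMb(Z)$.

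Pass to the finite index subgroup of $\Gamma$ which fixes every torsion $\Spin^c$ structure, has determinant 1 on $H_1(Z;\Q)$, and has trivial signs in Lemma~\ref{lem:natural}. By that lemma, every composition factor of $\HMb(Z)$ occurs in $\Lambda^*H^1(Z;\Q)$. Since the determinant is 1, this representation is isomorphic to $\Lambda^*H_1(Z;\Q)$. We conclude using Lemma~\ref{lem:homology}.
\end{proof}

\section{The action of the mapping class group}

We now choose the submanifold $N$.

\begin{lem}\label{lem:support}
Every closed 3-manifold $Y$ contains a compact, connected submanifold $N$, with non-empty boundary, such that the following hold:
\begin{enumerate}
\item The image of $\Gamma(N)$ has finite index in $\MCG(Y)$.
\item The manifold $N$ is obtained from a disjoint union of balls, copies of $T^3$ and $S^1\times S^2$, and circle bundles $P_1,\dots,P_l$ over connected surfaces with boundary, by attaching 1-handles, taking interior connected sums, and removing a ball.
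\end{enumerate}
\end{lem}

\begin{proof}
Write $Y=Y_1\#\cdots\#Y_r\#k(S^1\times S^2)$, as above. If $Y_i=T^3$, set $N_i:=Y_i$.

Otherwise, take $P\subseteq Y_i$ from Lemma~\ref{lem:irreducible}, and a ball $D$ which is disjoint from $P$ and contains the connected sum ball in its interior. Build $Y_i$ from $P\cup D$ by attaching handles of index 1, 2 and 3. Let $N_i$ be the union of $P$, $D$ and the 1-handles. Then $N_i$ is connected, and $\pi_1(N_i)\to\pi_1(Y_i)$ is surjective. Set
\[
N':=N_1\#\cdots\#N_r\#k(S^1\times S^2)\subseteq Y.
\]

The attaching spheres lie in $N'$, and the loop defining any slide can be homotoped into $N'$. Hence every element of $S$ has a representative supported in $N'$.

The kernel of the surjection $\Gamma(Y_i^\circ)\to\MCG(Y_i)$ is generated by the sphere twist, and by the diffeomorphisms which push the missing ball around loops. These also have representatives supported in $N'$. By Lemma~\ref{lem:irreducible}, the diffeomorphisms supported in $N'$ represent a finite index subgroup of each $\Gamma(Y_i^\circ)$, and hence of $K$. By equation~\eqref{eq:SK}, they represent a finite index subgroup of $\MCG(Y)$.

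Let $N$ be the complement of a small open ball in $N'$. Since $N'$ is connected, every orientation preserving diffeomorphism of $N'$ can be isotoped, relative to the boundary, to fix this ball pointwise. Both claims follow.
\end{proof}

\begin{lem}\label{lem:DN}
If $N$ is as in the second part of Lemma~\ref{lem:support}, then $DN$ is good.
\end{lem}

\begin{proof}
Each of the three operations used to build $N$ changes the double by surgeries on 0-spheres. Hence $DN$ is a connected sum of the closed circle bundles $DP_j$, and of copies of $S^3$, $S^1\times S^2$ and $T^3$.

Number the bundles so that $P_1,\dots,P_e$ are the ones with orientable base. For each $j\le e$, choose a fiber in the bottom copy of $P_j$ which misses the connected sum spheres. These knots are disjoint from the top copy of $N$. Frame them by the fibration, and write $Z(n_1,\dots,n_e)$ for the result of surgery with the following slopes. For an integer $n_j\ge0$, we use the slope which meets the fiber once and changes $DP_j$ into a bundle of Euler number $n_j$. For $n_j=\infty$, we use the fiber slope. This changes $DP_j$ into a connected sum of copies of $S^1\times S^2$, or into $S^3$. Note that $Z(0,\dots,0)=DN$.

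Choose $n_0$ so that Lemma~\ref{lem:orientable} applies to all of these bundles when the Euler number is at least $n_0$. We show that every $Z(n_1,\dots,n_e)$ is good, by induction on
\[
\sum_{n_j<n_0}(n_0-n_j).
\]
If this sum is zero, then the manifold is elementary, and Proposition~\ref{prop:elementary} applies. Otherwise some $n_j$ is less than $n_0$. The values $n_j$, $n_j+1$ and $\infty$ give a surgery triad. Its last two members have a smaller sum, so the first is good by Lemma~\ref{lem:triad}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $N\subseteq Y$ from Lemma~\ref{lem:support}. By Lemma~\ref{lem:DN} and Proposition~\ref{prop:double}, $Y$ is good. Apply the definition to $\ker U\subseteq\HM(Y)$, and use Lemma~\ref{lem:homology}. We obtain a finite index subgroup $\Gamma'\subseteq\Gamma(N)$ for which the composition factors of $\ker U$ occur in $\Lambda^*H_1(Y;\Q)$.

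Both actions factor through the image $G$ of $\Gamma'$ in $\MCG(Y)$, and $G$ has finite index. Finally, $U^j$ gives an equivariant embedding
\[
\ker U^{j+1}/\ker U^j\hookrightarrow\ker U.
\]
Hence the same group $G$ works for all of $\HM(Y)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torelli}]
Let $I$ be the subgroup of $G$ which acts trivially on $H_1(Y;\Q)$, fixes the torsion $\Spin^c$ structures, and has trivial signs in Lemma~\ref{lem:natural}. It has finite index in the kernel in question.

By Lemma~\ref{lem:natural}, the image of $i$ has a finite filtration on whose quotients $I$ acts trivially. The cokernel of $i$ is finite dimensional, so it has such a filtration by Theorem~\ref{thm:main}. A group which acts trivially on the quotients of a finite filtration acts through a nilpotent group of unipotent operators.
\end{proof}

\section{Eigenvalues and Dehn twists}

\subsection{Eigenvalues}

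\begin{proof}[Proof of Theorem~\ref{thm:eigen}]
Choose $m\ge1$ so that $f^m\in G$. Let $\lambda$ be an eigenvalue of $f_*$. By Theorem~\ref{thm:main}, $\lambda^m$ is an eigenvalue of $f^m$ on $\Lambda^*H_1(Y;\C)$. Hence $\lambda^m=(\mu_{j_1}\cdots\mu_{j_k})^m$ for some distinct indices. This proves the first claim, and shows that $|\lambda|\le M(f)$.

For the reverse inequality, replace $f$ by a power which fixes a torsion $\Spin^c$ structure $\frs$. Decompose
\[
H^1(Y;\C)=H_+\oplus H_0\oplus H_-
\]
into the sums of the generalized eigenspaces of $(f^{-1})^*$ whose eigenvalues have modulus greater than, equal to, and less than 1. Since $f$ has determinant $\pm1$, the determinant on $H_+$ has modulus $M(f)$.

Complexify the spectral sequence of Theorem~\ref{thm:KM}. The part of $E^3$ on which the eigenvalues have modulus $M(f)$ is
\[
\Lambda^{\mathrm{top}}H_+\otimes\Lambda^*H_0\otimes\C[U,U^{-1}].
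\]
By Lemma~\ref{lem:natural}, this is a direct summand of the complex $(E^3,d^3)$. The differential lowers the exterior degree by 3. If the summand were acyclic, then $1+x^3$ would divide its Poincar\'e polynomial
\[
x^{\dim H_+}(1+x)^{\dim H_0}.
\]
This is impossible, since $e^{\pi\sqrt{-1}/3}$ is not a root of the latter.

As $E^4=E^\infty$, there is an eigenvalue of modulus $M(f)$ on $\HMb(Y,\frs)\otimes\C$. Since $U$ is invertible, it occurs in arbitrarily large degrees. In those degrees $i$ is an isomorphism, so it occurs in $\HM(Y)\otimes\C$.

For the final claim, Kronecker's theorem says that $M(f)=1$ exactly when every $\mu_j$ is a root of unity. In that case the eigenvalues of $f_*$ are roots of unity. There are only finitely many of them, since they all occur on $\ker U$. The converse follows from the formula for the largest modulus.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
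Remove a ball from each $X_j$. Since $b^+(X_1)\ge2$, the mixed map of the first piece gives an element $x\in\HM(Y)$. The second piece gives a linear functional $\ell$ on $\HM(Y)$. The composition law for mixed maps \cite[Sections~3.5 and~3.6]{KM} gives
\[
m_n=\pm\ell(f_*^nx).
\]
The element $x$ lies in a finite dimensional invariant subspace. On this subspace $f_*$ has spectral radius at most $M(f)$, by Theorem~\ref{thm:eigen}.
\end{proof}

\subsection{Dehn twists}

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
Let $N=T\times[0,1]$ be a collar of $T$, so that $DN=T^3$. Write $\tau_a$ for the action of $t_a$ on $Y\#T^3$, through the second summand.

We first analyze $\tau_a$. Let $N'$ be the punctured $T^3$ in this connected sum. The group $\Gamma(N')$ surjects onto $\MCG(T^3)=\SL_3(\Z)$. The kernel has order at most 2, since every loop of points in $T^3$ is traced out by a loop of translations. The double $DN'=T^3\#T^3$ is elementary. By Propositions~\ref{prop:elementary} and~\ref{prop:double}, $\HM(Y\#T^3)$ is a controlled representation of $\Gamma(N')$.

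Fix $j$, and let $V_1=\ker U^j\subseteq\HM(Y\#T^3)$. On a finite index subgroup $\Delta\subseteq\Gamma(N')$, the composition factors of $V_1$ are copies of $\Q$, the standard representation $\Q^3$, and its dual. A finite index subgroup of $\SL_3(\Z)$ has vanishing first cohomology with coefficients in any finite dimensional rational representation \cite[Section~16]{BMS}. The finite kernel does not affect rational cohomology, so there are no non-trivial extensions between these factors. Hence $V_1|_\Delta$ is a direct sum of them.

On $H_1(T^3;\Q)$ we have $\tau_a(x)=x+(x\cdot T)a$, and $a\cdot T=0$. It follows that $(\tau_a-1)(\tau_b-1)$ vanishes on $\Q$, on $\Q^3$ and on its dual. It therefore vanishes on $V_1$, for all $a$ and $b$ in a finite index sublattice of $H_1(T;\Z)$.

Now let $V_0=\ker U^k\subseteq\HM(Y)$, and take $j$ large. Lemma~\ref{lem:double} shows that
\begin{equation}\label{eq:square}
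\bigl((t_a)_*-\id\bigr)\bigl((t_b)_*-\id\bigr)=0\quad\text{on }V_0,
\end{equation}
for all $a$ and $b$ in a finite index sublattice, which may depend on $k$.

It remains to remove the dependence on $k$. The twists $t_a$ commute, and are unipotent on $H_1(Y;\Q)$. By Theorem~\ref{thm:main}, there is an $m\ge1$ such that every $(t_{ma})_*$ is unipotent on every $\ker U^k$. The matrix entries of $(t_{ma})_*|_{V_0}$ are then polynomials in $a$. A polynomial identity which holds on a finite index sublattice holds everywhere. Hence equation~\eqref{eq:square} holds for all elements of $mH_1(T;\Z)$, and for all $k$.

Set $L(a):=(t_{ma})_*-\id$. Then $L(a)L(b)=0$. Since $t_{a+b}=t_at_b$, we also have $L(a+b)=L(a)+L(b)$.
\end{proof}

\end{document}
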